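\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Fibered generalized Kummer fourfolds]{A numerical characterization of fibered generalized Kummer fourfolds}
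\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a hyperk\"ahler fourfold, and let $l$ be the class of a Lagrangian fibration on $X$. We prove that $X$ is a deformation of a generalized Kummer fourfold if $l^2m^2=6$ for some integral class $m$. For fibered fourfolds, this settles the first case not classified by Debarre, Huybrechts, Macr\`i and Voisin, and proves the Kummer analogue of a conjecture of O'Grady. When $m$ is the class of a second fibration and $l+m$ is ample, we describe $X$ explicitly as a sextic cover of $\PP^2\times\PP^2$, determined by an element of the tensor product of two Hesse pencils.
\end{abstract}

\maketitle

\section*{Introduction and preliminaries}

A \emph{hyperk\"ahler fourfold} is a simply connected compact K\"ahler manifold $X$ of dimension $4$ such that $H^0(X,\Omega^2_X)$ is spanned by a symplectic form. The standard examples are the Hilbert square of a K3 surface and the \emph{generalized Kummer fourfold} $K_2(T)$ of an abelian surface $T$, which is a fiber of the sum map $T^{[3]}\to T$ (see \cite{Be}). Their deformations are said to be \emph{of $K3^{[2]}$ type} and \emph{of Kummer type}, respectively.

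A \emph{Lagrangian fibration} is a surjective morphism with connected fibers from $X$ to a normal projective variety $B$ with $0<\dim B<4$. By work of Matsushita \cite{M1,M2}, all its fibers have dimension $2$, and the smooth ones are abelian surfaces. If $X$ is projective, then $B\cong\PP^2$ by a theorem of Huybrechts and Xu \cite{HX}. We call $l\in H^2(X,\ZZ)$ a \emph{fibration class} if it is primitive, $l^4=0$, and $l$ is the first Chern class of a semiample line bundle. Thus $X$ has a fibration class exactly when it has a Lagrangian fibration. Line bundles with classes $l,m$ will be written $L,M$.

\subsubsection*{Numerical invariants}

The group $H^2(X,\ZZ)$ carries the Beauville--Bogomolov form $q$, a primitive integral symmetric bilinear form of signature $(3,b_2-3)$. We write $q(\alpha)$ for $q(\alpha,\alpha)$. There is a positive constant $c_X$ such that $\alpha^4=c_Xq(\alpha)^2$ for every $\alpha$. For fourfolds of Kummer type, $c_X=9$ and the lattice is $U^{\oplus3}\oplus\langle-6\rangle$, where $U$ is the hyperbolic plane.

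Given integral classes $l,m$ with $l^4=0$, one sets
$$
a=\tfrac12\,l^2m^2 .
$$
If $l$ is the pullback of a line under a Lagrangian fibration over $\PP^2$, and $m$ induces a polarization of type $(d_1,d_2)$ on the smooth fibers, then $a=d_1d_2$.

\subsubsection*{The classification problem}

A basic question is to what extent these invariants determine the deformation type. Guan \cite{Gu} showed that $b_2=23$ or $b_2\le 8$. O'Grady \cite{OG} conjectured that $X$ is of $K3^{[2]}$ type whenever $H^2(X,\ZZ)$, with its quartic intersection form, is isomorphic to that of a Hilbert square. For Lagrangian fibrations by Jacobians of genus $2$ curves there was an earlier classification by Markushevich \cite{Mar}.

O'Grady's conjecture was proved by Debarre, Huybrechts, Macr\`i and Voisin \cite{DHMV}, who showed that $X$ is of $K3^{[2]}$ type as soon as it has two classes with $a=1$. In section 9 of the same paper they prove that $a=2$ is impossible, and that when $a=3$ the form $q$ is even, $q(l,m)=\pm1$, and
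\begin{equation}\label{numerics}
\begin{gathered}
\alpha^4=9q(\alpha)^2,\qquad \chi(X,D)=3\binom{q(D)/2+2}{2},\\
(b_2,b_3)\in\{(5,0),\ (6,4),\ (7,8)\},
\end{gathered}
\end{equation}
for all classes $\alpha$ and all line bundles $D$. In each of the three cases the Euler number $c_4=48+12b_2-3b_3$ equals $108$. The Riemann--Roch theorem, which includes the relation $3c_2^2-c_4=2160$, then gives
\begin{equation}\label{chern}
c_2\,\alpha^2=54\,q(\alpha),\qquad c_2^2=756 .
\end{equation}
Fourfolds of Kummer type have classes with $a=3$, and realize the Betti numbers $(7,8)$. The results of \cite{DHMV} leave open whether they are the only fourfolds with $a=3$.

\subsubsection*{The Kummer case}

We show here that they are the only ones when $l$ is a fibration class (Theorem \ref{main}). In particular, the Kummer analogue of O'Grady's conjecture holds for all fourfolds with a Lagrangian fibration (Corollary \ref{ogrady}). The existence of the fibration is a hypothesis which we do not remove. It becomes superfluous if one invokes the hyperk\"ahler SYZ conjecture (Remark \ref{syz}). The proof also gives explicit equations for a three-dimensional family of fourfolds of Kummer type (Theorem \ref{explicit}).

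As in \cite{DHMV}, we start by deforming $X$ until its Picard lattice is $U$, and then examine its nef cone. For $a=1$ this leads to a divisorial contraction. For $a=3$ we find that there is no birational contraction at all; the small ones are ruled out by means of the Hodge index theorem in $H^4$. Hence $X$ has two fibrations, and is a cover of degree $6$ of $\PP^2\times\PP^2$. On each smooth fiber this restricts to the sextic plane attached to a $(1,3)$-polarized abelian surface. Those covers and their Heisenberg symmetry were studied by Casnati \cite{Ca} and Dias \cite{Di}, and we use the same symmetry, in the two directions at once.

Section \ref{planes} contains two lemmas, on fibration classes and on planes. In section \ref{reduction} we construct the second fibration, and in section \ref{covers} we determine the multiplication table of the resulting cover. The main results are proved in section \ref{characterization}, and section \ref{examples} contains two examples.

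\section{Fibration classes and planes}\label{planes}

We shall need to know that a fibration class is the pullback of a line, and not a fraction of it. Statements of this kind go back to \cite{KV}; in dimension $4$ there is a short proof.

\begin{lemma}\label{pullback}
Let $l$ be a fibration class on a projective hyperk\"ahler fourfold $X$. Then $L=\pi^*\cO(1)$ for a Lagrangian fibration $\pi\colon X\to\PP^2$.
\end{lemma}

\begin{proof}
The multiples of $L$ define a Lagrangian fibration $\pi\colon X\to\PP^2$, which is flat, and $\pi^*\cO(1)=L^k$ for some $k\ge1$. Suppose that $k\ge2$. By Koll\'ar's theorems \cite[Theorem 10.19]{Ko}, for $s\geq1$ the sheaves $R^i\pi_*L^s$ are torsion free and have no higher cohomology. Since $q(l)=0$, we have $\chi(L)=\chi(\cO_X)=3$, and therefore
\begin{equation}\label{three}
h^0(\pi_*L)+h^0(R^2\pi_*L)\ge 3 .
\end{equation}
The restriction of $L$ to a general fiber is a torsion line bundle. It must be trivial, for otherwise both sheaves in (\ref{three}) would vanish. Thus $\pi_*L^s$ is reflexive of rank one for every $s\in\ZZ$, say $\pi_*L^s=\cO(d_s)$, and $d_{s+k}=d_s+1$.

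As $L^{1-k}$ has no sections, $d_1\le0$. As $H^2(\cO(d_{k-1}))=0$, we have $d_{k-1}\ge-2$, that is, $d_{-1}\ge-3$. By relative duality the double dual of $R^2\pi_*L$ is $\cO(-3-d_{-1})$. Both terms in (\ref{three}) are therefore at most $1$, a contradiction.
\end{proof}

Suppose that $l^4=0$ and $l^2m^2=6$. Since $q$ is even and $q(l,m)=\pm1$, we can change the sign of $m$ and add a multiple of $l$ so as to obtain the following situation.

\begin{definition}
A \emph{sextic triple} $(X,l,m)$ consists of a hyperk\"ahler fourfold and two integral classes such that
$$
l^2m^2=6,\qquad q(l)=q(m)=0,\qquad q(l,m)=1 .
$$
\end{definition}

A \emph{plane} in $X$ is a submanifold $P\cong\PP^2$. It is Lagrangian, so its normal bundle is $\Omega^1_P$, and
\begin{equation}\label{planenumbers}
P^2=3,\qquad c_2\,P=-3 .
\end{equation}
The \emph{line class} of $P$ is the rational $(1,1)$-class $\lambda$ such that $q(\lambda,\alpha)$ is the degree of $\alpha$ on a line of $P$, for every $\alpha\in H^2(X,\QQ)$. Computations with (\ref{planenumbers}) were used by Hassett and Tschinkel to find $q(\lambda)$ on fourfolds of known type (see \cite{HT}). We do not know the cohomology ring of $X$, and use the index theorem instead.

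\begin{lemma}\label{index}
Let $(X,l,m)$ be a sextic triple. Let $P_1,\dots,P_k$, with $k\geq 1$, be disjoint planes in $X$ with the same line class $\lambda$, and assume that $q(\lambda)$ is a negative even integer. Then $q(\lambda)=-2$ and $k\le5$.
\end{lemma}

\begin{proof}
Put $b=b_2(X)\geq 5$ and $q(\lambda)=-2n$. Let $u\in H^4(X,\QQ)$ be the image of the element of $\Sym^2H^2(X,\QQ)$ dual to $q$. It has type $(2,2)$. Polarizing the first formula in (\ref{numerics}) we get
$$
\lambda^2\alpha^2=3q(\lambda)q(\alpha)+6q(\lambda,\alpha)^2,\qquad u\,\alpha^2=3(b+2)q(\alpha),\qquad u^2=3b(b+2).
$$
We also have $P_i\,\alpha^2=q(\lambda,\alpha)^2$, and hence $P_i\,u=q(\lambda)$. Set
$$
p=\frac{\lambda^2}{6}-\frac{q(\lambda)}{6(b+2)}\,u,\qquad P_i'=P_i-p,\qquad c'=c_2-\frac{18}{b+2}\,u .
$$
By these formulas and (\ref{chern}), the real $(2,2)$-classes $P_i'$ and $c'$ are orthogonal to all products of two classes of degree $2$. In particular they are primitive with respect to any K\"ahler class. By the Hodge index theorem, the intersection form is positive definite on their span.

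Using (\ref{chern}) and (\ref{planenumbers}) we find
$$
p^2=P_i\,p=\frac{2n^2(b+1)}{3(b+2)},\qquad (P_i')^2=3-p^2,
$$
$$
(c')^2=\frac{216(7-b)}{b+2},\qquad c'P_i'=\frac{36n}{b+2}-3 .
$$
If $n\ge3$, then $(P'_i)^2<0$. If $n=2$, the determinant of the intersection matrix of $c'$ and $P_i'$ is
$$
\frac{72(7-b)(b+10)-9(22-b)^2}{(b+2)^2}=-\frac{9(9b-38)}{b+2}<0 .
$$
Thus $n=1$, and $p^2\ge4/7$. Finally,
$$
0\le(P_1'+\dots+P_k')^2=3k-k^2p^2
$$
gives $k\le 21/4$.
\end{proof}

\section{Reduction to sextic covers of a product of planes}\label{reduction}

We recall that Lagrangian fibrations deform with their class: if $L$ is the pullback of an ample line bundle under a Lagrangian fibration, then $L$ is semiample on all small deformations of the pair $(X,L)$ (see \cite{M4}).

\begin{lemma}\label{deform}
Let $(X,l,m)$ be a sextic triple in which $l$ is a fibration class. Then there is a sextic triple $(X_1,l,m_1)$, with $X_1$ a small deformation of $X$, such that $l$ is a fibration class on $X_1$ and $\Pic(X_1)=\ZZ l\oplus\ZZ m_1$.
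\end{lemma}

\begin{proof}
Write $H^2(X,\ZZ)=(\ZZ l\oplus\ZZ m)\oplus\Lambda$, an orthogonal sum. The lattice $\Lambda$ has signature $(2,b_2-4)$, and so has rank at least $3$. The period of a small deformation of $(X,L)$ has the form $\sigma+zl$, where $z\in\CC$ and $\sigma\in\Lambda\otimes\CC$ satisfies $q(\sigma)=0$, $q(\sigma,\bar\sigma)>0$. By the local Torelli theorem, all pairs $(\sigma,z)$ of this kind close to the initial one occur.

The positive real plane spanned by the real and imaginary parts of $\sigma$ varies in an open subset of the Grassmannian of $\Lambda\otimes\RR$. We can thus choose $\sigma$ so that this plane neither contains, nor is orthogonal to, a non-zero vector of $\Lambda$. The homomorphism $q(\sigma,\cdot)\colon\Lambda\to\CC$ is then injective. Its image is dense, since no non-zero real linear form on $\CC$ takes only integer values on it. So we may take $z=-q(\sigma,v)$ with $v\in\Lambda$. The integral classes orthogonal to $\sigma+zl$ are then spanned by $l$ and
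$$
m_1=m+v-\tfrac12q(v)\,l ,
$$
and $q(m_1)=0$, $q(l,m_1)=1$.
\end{proof}

A sextic triple with $\Pic(X)=\ZZ l\oplus\ZZ m$ is projective, by Huybrechts' criterion \cite{Hu1}, because $q(l+m)>0$. We choose signs so that $l$ and $m$ span the closure of the positive cone; this is automatic if $l$ is nef.

\begin{lemma}\label{walls}
Let $(X,l,m)$ be a sextic triple with $\Pic(X)=\ZZ l\oplus\ZZ m$. Let $R$ span a boundary ray of the nef cone, and suppose that $q(R)>0$. Then $R$ is proportional to $l+m$, and the corresponding contraction is small. Its exceptional locus consists of $k$ disjoint planes, $1\le k\le5$, which have the same line class $\pm(m-l)$.
\end{lemma}

\begin{proof}
Since $R$ is big, there is an effective $\QQ$-divisor $\Delta$ whose class lies just outside the nef cone, beyond $R$. The cone theorem for the pair $(X,\varepsilon\Delta)$ shows that the ray of $R$ is rational and defines a birational extremal contraction $\varphi\colon X\to\overline X$. Let $\delta$ generate the orthogonal complement of $R$ in $\Pic(X)$. Then $q(\delta)$ is negative and even. As $\Pic(X)$ is unimodular, the class dual under $q$ to a contracted curve is an integral multiple of $\delta$.

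Suppose that $\varphi$ is divisorial, with prime exceptional divisor $E$. We use the following facts about symplectic resolutions (see \cite{Ka}, in particular Theorem 2.3, and \cite{Wi}). The singular locus $S=\varphi(E)$ of $\overline X$ is a surface. Near a general point of $S$, the map $\varphi$ is the product of a smooth germ and the minimal resolution of a Du Val singularity. The surface $S$ has finitely many singular points, and its normalization $S^\nu$ has Du Val singularities and trivial canonical bundle. The minimal resolution of $S^\nu$ is therefore a K3 or an abelian surface, and
\begin{equation}\label{chiS}
\chi(\cO_S)\le\chi(\cO_{S^\nu})\le2 .
\end{equation}

If $C$ is a component of a general fiber of $E\to S$, then $-2\le E\cdot C<0$. From $R^3E=0$ we get $q(R,E)=0$, so $E$ too is an integral multiple of $\delta$. It follows that $E=\pm\delta$ and $q(E)=-2$. By (\ref{numerics}), $\chi(\cO_X(-E))=0$. Now $-E$ is $\varphi$-ample and $K_X$ is trivial, so the higher direct images of $\cO_X$ and $\cO_X(-E)$ vanish, while $\varphi_*\cO_X(-E)$ is the ideal sheaf of $S$. Hence
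$$
\chi(\cO_S)=\chi(\cO_X)-\chi(\cO_X(-E))=3,
$$
contrary to (\ref{chiS}).

Thus $\varphi$ is small. By the theorem of Wierzba and Wi\'sniewski \cite{WW}, its exceptional locus is a disjoint union of planes, and its flop is the Mukai flop of these planes. Their line classes are integral multiples of $\delta$, all of the same sign. By Lemma \ref{index}, each has square $-2$, so they are all equal to $m-l$ or all equal to $l-m$, and $R$ is proportional to $l+m$. The same lemma gives $k\leq 5$.
\end{proof}

\begin{proposition}\label{second}
Let $(X,l,m)$ be a sextic triple with $\Pic(X)=\ZZ l\oplus\ZZ m$. If $l$ is a fibration class, then so is $m$, and $l+m$ is ample.
\end{proposition}

\begin{proof}
If $m$ is nef, put $X'=X$. Otherwise the nef cone of $X$ is spanned by $l$ and $l+m$, and we let $X'$ be the flop of the contraction in Lemma \ref{walls}. It is a projective hyperk\"ahler fourfold, deformation equivalent to $X$ \cite{Hu1}, and we identify the two Picard lattices. The nef cone of $X'$ has $l+m$ on its boundary and lies on the side of $m$. By Lemma \ref{walls} its other boundary ray is spanned by $m$. So in both cases $l+m$ is nef and big on $X$, and $m$ is nef on $X'$. Since $q(m-l,m)<0$, the class $m-l$ is not effective.

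We first show that $h^0(M)\ge2$. Let $\pi\colon X\to\PP^2$ be the fibration with $L=\pi^*\cO(1)$ given by Lemma \ref{pullback}. The bundle $M$ is $\pi$-ample, so its higher direct images vanish, and $\mathcal V=\pi_*M$ is locally free of rank $3$. We have
$$
\chi(\mathcal V(j))=\chi(M\otimes L^j)=3\binom{j+2}{2},
$$
whence $\deg\mathcal V=0$. Moreover $H^0(\mathcal V(-1))=0$, and $H^i(\mathcal V(j))=0$ for $i,j\ge1$ by Kawamata--Viehweg vanishing. By Castelnuovo--Mumford regularity $\mathcal V(3)$ is globally generated. It therefore has a trivial direct summand of rank
$$
\dim\Hom(\mathcal V(3),\cO)=h^2(\mathcal V).
$$
If this number were at least $2$, we would get $\mathcal V\cong\cO(-3)^{\oplus2}\oplus\cO(6)$, and $\mathcal V(-1)$ would have sections. Hence $h^0(M)\ge\chi(\mathcal V)-h^2(\mathcal V)\ge2$.

On a projective klt pair of dimension $4$, a nef log canonical divisor of positive Iitaka dimension is semiample \cite{Fu}. Applying this to $(X',\varepsilon D)$ with $D\in|M|$, we see that $m$ is a fibration class on $X'$. By Lemma \ref{pullback}, $h^0(M)=3$, and $|M|$ has no base points on $X'$.

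It remains to exclude the flop. Suppose that it occurs, and let $P_1,\dots,P_k\subset X$ be the flopped planes. Since $l$ is nef, their line class is $m-l$, so
$$
L|_{P_i}=\cO(1),\qquad M|_{P_i}=\cO(-1).
$$
Thus each $P_i$ is a section of $\pi$, and the base locus of $|M|$ on $X$ is the union of the $P_i$. A general fiber $A$ of $\pi$ meets this union transversally in $k$ points. Let $\widetilde X$ be the blow-up of $X$ along the planes, $G$ its exceptional divisor, and $\widetilde A$ the strict transform of $A$. The morphism $\widetilde X\to X'\to\PP^2$ is given by the class $m-G$, and
$$
(m-G)^2\cdot\widetilde A=6-k>0 .
$$
So $\widetilde A$ maps onto $\PP^2$. The restriction $H^0(X,M)\to H^0(A,M|_A)$ is then injective, and hence bijective. It follows that the base locus of the complete linear system of $M|_A$ consists of $k$ points, with $1\le k\le5$. But $M|_A$ has type $(1,3)$, so this base locus is invariant under a group of $9$ translations. This is impossible, and $X'=X$.
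\end{proof}

\section{Sextic covers and Hesse pencils}\label{covers}

Let $V$ and $V'$ be three-dimensional vector spaces with volume forms, and let $\PP$ and $\PP'$ be the planes of lines in them. Set
$$
Y=\PP\times\PP',\qquad \cN=\Omega^1_{\PP}\boxtimes\Omega^1_{\PP'} .
$$
The wedge products on the two factors define a non-degenerate symmetric form $g\colon\cN\otimes\cN\to\omega_Y$. A symmetric trilinear form $c$ on $\cN$ with values in $\omega_Y$ determines, for each local section $u$ of $\cN$, an endomorphism $C_u$ of $\cN$ by the rule
$$
g(C_uv,w)=c(u,v,w).
$$
The forms such that $\tr C_u=0$ for all $u$ make up the direct summand
$$
(\Sym^3T_{\PP}\otimes\omega_\PP)\boxtimes(\Sym^3T_{\PP'}\otimes\omega_{\PP'})\subset\Sym^3\cN^\vee\otimes\omega_Y .
$$
Its space of global sections is $\Sym^3V\otimes\Sym^3V'$.

\begin{definition}\label{algebra}
Let $F\in\Sym^3V\otimes\Sym^3V'$, and let $c$ be the corresponding form. We denote by $\cA_F$ the sheaf $\cO_Y\oplus\cN\oplus\omega_Y$ with the following commutative multiplication, whose unit is $1\in\cO_Y$. Choose a local generator $e$ of $\omega_Y$, and use it to regard $g$ and $c$ as scalar forms. For $u,v\in\cN$ put
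\begin{equation}\label{table}
\begin{aligned}
uv&=g(Bu,v)\cdot1+C_uv+g(u,v)\,e,\\
ue&=g(s,u)\cdot1+Bu,\\
e^2&=r\cdot1+s .
\end{aligned}
\end{equation}
Here, if $\rho$ is the endomorphism of $\cN$ such that $g(\rho u,v)=\tr(C_uC_v)$, the endomorphism $B$, the section $s$ of $\cN$ and the function $r$ are given by
\begin{equation}\label{constants}
B=\frac{\rho}{2}-\frac{\tr\rho}{12}\,\mathrm{Id},\qquad g(s,u)=\frac{\tr(BC_u)}{3},\qquad r=\frac{\tr B^2}{4}.
\end{equation}
When $\cA_F$ is associative we set $X_F=\Spec_Y\cA_F$.
\end{definition}

The multiplication does not depend on the choice of $e$, and it is polynomial in $F$. For $\tau\in\CC^*$, multiplying the three summands by $1,\tau,\tau^2$ gives an isomorphism
\begin{equation}\label{scaling}
\cA_{\tau F}\cong\cA_F .
\end{equation}

For the rest of this section, $(X,l,m)$ is a sextic triple in which $l$ and $m$ are fibration classes and $l+m$ is ample. By Lemma \ref{pullback}, the two fibrations give a finite flat morphism
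$$
f=(\pi,\pi')\colon X\longrightarrow Y
$$
of degree $l^2m^2=6$.

\begin{lemma}\label{structure}
The algebra $\cA=f_*\cO_X$ is isomorphic to $\cA_F$ for some $F\in\Sym^3V\otimes\Sym^3V'$.
\end{lemma}

\begin{proof}
Fix a trivialization of $\omega_X$. Duality for $f$ gives a linear map $t\colon\cA\to\omega_Y$ such that $(x,y)\mapsto t(xy)$ is a perfect pairing. As $H^0(\omega_Y)=0$, we have $t(1)=0$. The trace $\Tr\colon\cA\to\cO_Y$ of the algebra corresponds under the pairing to a map $\omega_Y\to\cA$. Since $\Tr(1)=6$, its image spans with $1$ a non-degenerate subbundle of rank $2$. The latter is the sum of two isotropic line subbundles. One is $\cO_Y\cdot1$, and we identify the other with $\omega_Y$ by means of $t$. Thus
$$
\cA=\cO_Y\oplus\cN_0\oplus\omega_Y,\qquad\cN_0=\ker t\cap\ker\Tr,
$$
where $\cN_0$ is orthogonal to the other two summands, and $\cN_0\cong\cN_0^\vee\otimes\omega_Y$.

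We next identify $\cN_0$. Let $p\colon Y\to\PP$ be the projection. Matsushita \cite{M3} proved that $R^i\pi_*\cO_X\cong\Omega^i_\PP$. The summands $\cO_Y$ and $\omega_Y$ account for $i=0$ and $i=2$, so $Rp_*\cN_0\cong\Omega^1_\PP[-1]$. Since $M$ is $\pi$-ample, $R\pi_*M$ is a vector bundle of rank $3$, all of which is accounted for by the summand $\cO_Y(0,1)$ of $\cA(0,1)$. Therefore $Rp_*\cN_0(0,1)=0$, and by relative duality $Rp_*\cN_0(0,-1)=0$. The relative Beilinson spectral sequence, with terms
$$
E_1^{-i,j}=R^jp_*\cN_0(0,1-i)\boxtimes\Omega^i_{\PP'}(i),\qquad i=0,1,2,
$$
converges to $\cN_0(0,1)$. Its only non-zero term is the one with $i=j=1$, and so $\cN_0\cong\cN$. As $H^0(\Sym^2T_\PP\otimes\omega_\PP)=0$, every symmetric $\omega_Y$-valued form on $\cN$ is a constant multiple of $g$. We may thus assume that $t(uv)=g(u,v)$.

Let $e$ be a local generator of the summand $\omega_Y$, and define $c$, $B$, $s$, $r$ by
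$$
c(u,v,w)=t(uvw),\quad g(Bu,v)=t(uve),\quad g(s,u)=t(ue^2),\quad r=t(e^3).
$$
The multiplication of $\cA$ is then given by (\ref{table}). In particular $\tr C_u=\Tr(u)=0$, so $c$ corresponds to a tensor $F$. We have to check (\ref{constants}).

The component in $\cN$ of the identity $u(vw)=v(uw)$ reads
$$
C_uC_vw-C_vC_uw+g(Bv,w)u-g(Bu,w)v+g(v,w)Bu-g(u,w)Bv=0 .
$$
Take the trace of the left side as a linear function of $u$, remembering that $C_ux=C_xu$. This gives $2B+(\tr B)\,\mathrm{Id}=\rho$, which is the first formula in (\ref{constants}). The components in $\cN$ and in $\cO_Y$ of $e(vw)=v(ew)$ are
$$
\begin{aligned}
BC_vw+g(v,w)s&=g(s,w)v+C_vBw,\\
g(s,C_vw)+g(v,w)r&=g(Bv,Bw).
\end{aligned}
$$
Taking the trace of the first as a function of $v$, we obtain $\tr(BC_w)=3g(s,w)$. Contracting the second with $g$, we obtain $4r=\tr B^2$.
\end{proof}

A \emph{Hesse pencil} in $\Sym^3V$ is a subspace of the form
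$$
\langle\, v_0^3+v_1^3+v_2^3,\ v_0v_1v_2\,\rangle,
$$
where $v_0,v_1,v_2$ is a basis of $V$. It is the space of invariants of the Heisenberg subgroup of $SL(V)$ generated by $v_j\mapsto v_{j+1}$ and $v_j\mapsto\zeta^jv_j$, where $\zeta$ is a primitive cube root of unity. A Hesse pencil is spanned by any of its smooth members together with the Hessian of that member (see \cite{AD}). Consequently a smooth cubic belongs to only one Hesse pencil.

\begin{lemma}\label{hesse}
The tensor $F$ constructed in Lemma \ref{structure} belongs to $\cH\otimes\cH'$, for some Hesse pencils $\cH\subset\Sym^3V$ and $\cH'\subset\Sym^3V'$.
\end{lemma}

\begin{proof}
Let $A=\pi^{-1}(x)$ be a smooth fiber. The finite map $A\to\PP'$ is defined by the complete linear system of the $(1,3)$-polarization $M|_A$. The group $\Gamma\cong(\ZZ/3)^2$ of translations preserving $M|_A$ acts on $\PP'$ through a Heisenberg subgroup of $SL(V')$ (see \cite[Chapter 6]{BL}). It also acts on the algebra $\cA_x=\pi'_*\cO_A$, the restriction of $\cA$ to $\{x\}\times\PP'$.

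The restriction of $t$ is an element of $\Hom(\cA_x,\omega_{\PP'})=H^0(A,\omega_A)$, so it is $\Gamma$-invariant. Hence the summand $\cN_x\subset\cA_x$ and the restriction of $c$ to it are invariant too. Since $\Omega^1_{\PP'}$ is simple, $\cN_x$ is equivariantly isomorphic to $W\otimes\Omega^1_{\PP'}$, with the natural action on the second factor and with
$$
W=H^1(\PP',\cN_x)=H^1(A,\cO_A).
$$
Translations act trivially on $W$. Therefore the image of $F$ in $\Sym^3(V/x)\otimes\Sym^3V'$ lies in $\Sym^3(V/x)\otimes\cH'_x$, for some Hesse pencil $\cH'_x$.

Regard $F$ as a linear map $\Sym^3V^\vee\to\Sym^3V'$, which we may suppose non-zero. Its image is spanned by the values of the rational map
$$
\psi\colon\PP(V^\vee)\dashrightarrow\PP(\Sym^3V'),\qquad\xi\mapsto F(\xi^3).
$$
We have just shown that $\psi$ sends a general line into a Hesse pencil. If $\psi$ is constant, the image of $F$ is therefore contained in a Hesse pencil. If it is not, a general line dominates the corresponding pencil, and so $\psi(\xi)$ is a smooth cubic for general $\xi$. All general lines through $\xi$ are then mapped to the unique Hesse pencil containing $\psi(\xi)$, and this pencil again contains the image of $F$. The same argument, with the two fibrations exchanged, applies to the transpose of $F$.
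\end{proof}

\section{The characterization}\label{characterization}

\begin{theorem}\label{main}
Let $X$ be a hyperk\"ahler fourfold with a fibration class $l$. If $l^2m^2=6$ for some $m\in H^2(X,\ZZ)$, then $X$ is of Kummer type.
\end{theorem}

\begin{proof}
Fix Hesse pencils $\cH$ and $\cH'$, and let $Z\subset\cH\otimes\cH'\cong\CC^4$ be the set of those $F$ for which $\cA_F$ is associative. It is Zariski closed, and it is a cone by (\ref{scaling}). The schemes $X_F$ form a flat projective family over $Z$. Let $Z^\circ\subset Z$ be the open set over which they are smooth.

Any two Hesse pencils are projectively equivalent. So Proposition \ref{second} and Lemmas \ref{structure} and \ref{hesse} give the following statement.

\smallskip
$(*)$ \emph{If $(X_1,l_1,m_1)$ is a sextic triple such that $l_1$ is a fibration class and $\Pic(X_1)=\ZZ l_1\oplus\ZZ m_1$, then $X_1\cong X_F$ for some $F\in Z^\circ$.}
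\smallskip

We claim that $Z=\cH\otimes\cH'$. By Example \ref{kummer} and Lemma \ref{deform}, there is a triple as in $(*)$ with $X_1$ of Kummer type. Its small deformations on which $l_1$ and $m_1$ remain of type $(1,1)$ are parametrized, through their periods, by a complex manifold $\mathcal D$ of dimension $7-4=3$. On all of them $l_1$ is a fibration class, and outside a countable union of hypersurfaces of $\mathcal D$ the Picard group is $\ZZ l_1\oplus\ZZ m_1$. By $(*)$, almost every point of $\mathcal D$ is the period of some $X_F$, for some marking.

Suppose that $\dim Z\le3$. By (\ref{scaling}), every $X_F$ then occurs in one of finitely many families with base of dimension at most $2$. The periods of the hyperk\"ahler ones, for all possible markings, lie in a countable union of holomorphic images of manifolds of dimension at most $2$. Such a set meets $\mathcal D$ in a set of measure zero. This contradiction proves the claim.

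It follows that $Z^\circ$ is a Zariski open subset of $\CC^4$, and so is connected. All the smooth $X_F$ are thus deformation equivalent, and we have seen that some are of Kummer type. By Lemma \ref{deform} and $(*)$, a small deformation of $X$ is among them.
\end{proof}

The argument also gives the following description of the fourfolds with two fibrations.

\begin{theorem}\label{explicit}
Let $\cH$ and $\cH'$ be Hesse pencils.
\begin{enumerate}
\item The algebra $\cA_F$ is associative for every $F\in\cH\otimes\cH'$. The sextic cover $X_F$ of $\PP^2\times\PP^2$ is smooth for general $F$, and whenever it is smooth it is of Kummer type.
\item Let $X$ be a hyperk\"ahler fourfold with fibration classes $l$ and $m$ such that $l^2m^2=6$ and $l+m$ is ample. Then $X\cong X_F$ for some $F\in\cH\otimes\cH'$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) was established in the proof of Theorem \ref{main}. In part (2) we have $q(l,m)>0$, so $(X,l,m)$ is a sextic triple, and Lemmas \ref{structure} and \ref{hesse} apply.
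\end{proof}

\begin{corollary}\label{ogrady}
Let $X$ be a hyperk\"ahler fourfold with a Lagrangian fibration. Assume that there is a group isomorphism $H^2(X,\ZZ)\cong H^2(K_2(T),\ZZ)$ preserving the quartic intersection forms. Then $X$ is of Kummer type.
\end{corollary}

\begin{proof}
Transport to $H^2(X,\ZZ)$ the Beauville--Bogomolov form $q_0$ of $K_2(T)$, and let $l$ be a fibration class. Then $q_0(l)=0$. Let $d$ be the positive generator of $q_0(l,H^2(X,\ZZ))$. In a basis containing $l$, one row and one column of the Gram matrix are divisible by $d$, and their common entry is zero. So $d^2$ divides the discriminant, which is $\pm6$, and $d=1$. If $q_0(l,m)=1$, then $l^2m^2=6$, and Theorem \ref{main} applies.
\end{proof}

\begin{remark}\label{syz}
The hyperk\"ahler SYZ conjecture states that a nef line bundle with isotropic class is semiample. Let $(X,l,m)$ be any sextic triple. On a very general deformation on which $l$ has type $(1,1)$, the Picard group is $\ZZ l$, and one of $\pm l$ is nef (see \cite{Hu2}). The SYZ conjecture in dimension $4$ therefore allows one to drop the fibration from the hypotheses of Theorem \ref{main} and Corollary \ref{ogrady}. It is not used in any of the proofs above.
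\end{remark}

\section{Examples}\label{examples}

The first example supplies the fourfolds of Kummer type needed in the proof of Theorem \ref{main}. The second shows that Proposition \ref{second} depends on the value of $a$.

\begin{example}\label{kummer}
Let $T=E_1\times E_2$ be a product of elliptic curves. The projection to $E_2$ induces a surjective morphism from $K_2(T)$ to the fiber over $0$ of the sum map $\Sym^3E_2\to E_2$, which is a projective plane. The pullback of a line is a positive multiple of a fibration class $l$. As in the proof of Corollary \ref{ogrady}, there is an integral class $m$ with $q(l,m)=1$, and hence $l^2m^2=6$. After adding a multiple of $l$ to $m$ we obtain a sextic triple.
\end{example}

\begin{example}
Let $X$ be of $K3^{[2]}$ type, with $\Pic(X)=\ZZ l\oplus\ZZ m\cong U$ and $l$ nef, so that $a=1$. In this case $m$ is not nef. The class $m-l$ is represented by a prime divisor $E$, which is contracted by $l+m$ onto a K3 surface $S$ (see \cite{DHMV}). The Riemann--Roch formula is now $\chi(D)=\binom{q(D)/2+3}{2}$, and the computation in the proof of Lemma \ref{walls} gives
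$$
\chi(\cO_S)=3-\chi(\cO_X(-E))=2 .
$$
Thus equality holds in (\ref{chiS}), and the obstruction found for $a=3$ disappears.
\end{example}

\end{document}
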